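\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\renewcommand{\P}{\mathcal P}
\newcommand{\V}{\mathcal V}
\newcommand{\PV}{\mathcal{PV}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\rk}{\operatorname{rk}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The number of primitive Vassiliev invariants\\ grows at most exponentially}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that the number of independent primitive Vassiliev knot invariants of degree $m$ is at most exponential in $m$, and that the same holds for all Vassiliev invariants. The previously published bounds have factorial size. The proof works over the integers. Its main step shows that, modulo AS and IHX, every connected diagram with $g\ge1$ loops is a combination of diagrams of cutwidth $O(g^{3/4})$. For string links with $\ell\ge2$ components we find that the exponential growth rate is $\ell$, up to a bounded additive error.
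\end{abstract}

\section{Introduction}

\subsection{Vassiliev invariants}

A knot invariant extends to knots with double points if each double point is read as the difference of its two resolutions. It is a \emph{Vassiliev invariant} of degree $\le m$ if the extension vanishes on knots with $m+1$ double points. It is \emph{primitive} if it is additive under connected sum. For a field $k$, let $\V_m^k$ be the space of $k$-valued Vassiliev invariants of degree $\le m$, and $\PV_m^k$ the subspace of primitive ones. We study how fast the dimensions of these spaces grow.

\subsection{Modules of diagrams}

A \emph{diagram} is a finite graph with univalent and trivalent vertices and a cyclic order at each trivalent vertex. Univalent vertices are called \emph{legs}, and every component is required to have one. The word \emph{vertex} alone will mean a trivalent vertex. A diagram with $u$ legs and $2m-u$ vertices has \emph{degree} $m$. If it is connected, its first Betti number is $g=m-u+1$, and we say that it has $g$ \emph{loops}. As in \cite{Kn}, a diagram is \emph{fixed} if its legs are numbered, and \emph{free} otherwise. We use the standard relations AS, IHX and STU, see \cite{BN1,Kn}.

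\begin{definition}
We consider the following $\Z$-modules.
\begin{enumerate}
\item $\B_{m,u}$ is generated by the connected free diagrams of degree $m$ with $u$ legs, modulo AS and IHX.
\item $F(u)$ is generated by the connected fixed diagrams with $u$ legs, modulo AS and IHX.
\item $\A_m$ is generated by the diagrams of degree $m$ with legs attached to an oriented circle, modulo AS, IHX and STU. The connected diagrams generate a submodule $\P_m$.
\item $\A_m(\ell)$ and $\P_m(\ell)$ are defined likewise, with $\ell$ numbered oriented lines in place of the circle.
\end{enumerate}
\end{definition}

Closing the line maps $\A_m(1)$ onto $\A_m$ and $\P_m(1)$ onto $\P_m$. The link with topology is the following theorem, see \cite{BN1,Kon,CDM}.

\begin{theorem}[Bar-Natan, Birman--Lin, Kontsevich, Vassiliev]\label{classical}
For every field $k$, the space $\V_m^k/\V_{m-1}^k$ embeds in $\operatorname{Hom}(\A_m,k)$. For $m\ge2$, the dimension of $\PV_m^\Q/\PV_{m-1}^\Q$ is $\rk\P_m$.
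\end{theorem}

Bar-Natan computed $\rk\P_m$ for $m\le9$. Kneissler \cite{Kn} reached degree twelve, with the values $27,39,55$ for $m=10,11,12$, and showed that there is no $2$-torsion in this range. His upper bounds come from reducing, by computer, generating sets of factorial size.

The bounds published for general $m$ are of factorial size as well. Chmutov and Duzhin \cite{CD1} bounded the number of invariants of degree $m$ by $(m-1)!$. This was improved by Ng \cite{Ng}, Stoimenow \cite{St}, Bollob\'as and Riordan \cite{BR}, and Zagier \cite{Za}. Zagier's bound $O\big(m!\sqrt m\,(6/\pi^2)^m\big)$ is the best that we have found in the literature; see \cite[Section 14.5]{CDM} for a survey. In the other direction, Dasbach \cite{Da}, improving on \cite{CD2}, proved that $\rk\P_m$ grows faster than $e^{c\sqrt m}$ for every $c<\pi\sqrt{2/3}$. From Kneissler's data, Broadhurst \cite{Br} conjectured exponential growth with base $1.38\ldots$

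The purpose of this paper is to prove an exponential upper bound in all degrees. Two notions from graph theory are needed.

\subsection{Skeleta and width}\label{sectwidth}

The \emph{skeleton} of a connected diagram with $g\ge2$ loops is obtained by deleting univalent vertices with their edges as long as possible, and then smoothing the bivalent vertices. It is a connected trivalent graph with $2g-2$ vertices. Following \cite{Ku}, we may declare $a$ of the legs to be \emph{anchors}, which are never deleted. The skeleton of a connected diagram with $g\ge0$ loops and $a$ anchors has $2g-2+a$ vertices, whenever this number is positive.

\begin{definition}
A diagram has \emph{width} (or cutwidth) at most $b$ if its vertices can be ordered so that at most $b$ edges join any initial segment to the remaining vertices. Edges ending in a leg are not counted.
\end{definition}

Passing to a skeleton does not increase the width. A \emph{comb} is a tree whose vertices all lie on one path. Combs have width at most $1$, and by IHX every tree is an integral combination of combs.

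\section{Results}

Throughout, $C$ denotes an absolute constant, which we take to be a positive integer.

\subsection{Vassiliev invariants}

\begin{theorem}\label{main}
For all $m,\ell\ge1$, the $\Z$-module $\P_m(\ell)$ is generated by at most $(C+\ell)^{m+1}$ diagrams. In particular, for $m\ge2$,
$$\dim \PV_m^\Q/\PV_{m-1}^\Q\;\le\;(C+1)^{m+1}.$$
\end{theorem}

Since generators are counted over $\Z$, this also bounds the number of generators of the torsion subgroup of $\P_m$.

\begin{corollary}\label{corall}
Fix $\ell$ and $\rho>C+\ell$. Then $\A_m(\ell)$ is generated by $O(\rho^m)$ diagrams. In particular, $\dim\V_m^k=O\big((C+2)^m\big)$, uniformly in the field $k$.
\end{corollary}

For string links an exponential bound is the best possible, and the base is correct up to the additive constant.

\begin{corollary}\label{corlinks}
Let $\ell\ge2$, and let $v_m(\ell)$ be the dimension of the space of rational Vassiliev invariants of degree $\le m$ of string links with $\ell$ components. Then
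$$\ell\;\le\;\liminf_{m\to\infty}v_m(\ell)^{1/m}\;\le\;\limsup_{m\to\infty}v_m(\ell)^{1/m}\;\le\;\ell+C.$$
\end{corollary}

\subsection{Results about $\B_{m,u}$ and $F(u)$}

The statements above follow from a bound that separates loops from legs.

\begin{theorem}\label{thskel}
For each $g\ge2$ there is a set of at most $C^g$ trivalent graphs such that, for every $u\ge1$, the $g$-loop part of $F(u)$ is generated by diagrams whose skeleton is in this set. For $1\le u\le m$, the module $\B_{m,u}$ is generated by at most $C^{m-u+1}\binom mu$ diagrams.
\end{theorem}

This in turn comes from the following structure theorem, whose proof fills sections \ref{sectprin} to \ref{sectproof}. The other results are derived from it in section \ref{sectcount}.

\begin{theorem}\label{thwidth}
Every connected fixed diagram with $u\ge1$ legs and $g\ge1$ loops is equal in $F(u)$ to an integral combination of $g$-loop diagrams of width at most $200\,g^{3/4}$.
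\end{theorem}

\section{The principle behind the proof}\label{sectprin}

We shall show that in every non-zero quotient of the module of diagrams some narrow diagram survives. It is built from one leg inwards. The number of open strands is increased only when every way of keeping it constant gives zero. In that situation many relations hold, and this section describes them.

\subsection{Operators}

We use a standard consequence of AS and IHX, called \emph{pushing} (the Kirchhoff law of \cite{CDM}). Take a piece of a diagram, and attach the end of an additional edge in turn to each edge leaving the piece, always on the same side as seen from inside. Then the sum of the resulting diagrams is zero.

Fix a finite set of \emph{passive} labels. For a finite set $W$, consider connected diagrams with $n$ vertices and $g$ loops that have one \emph{active} leg for each element of $W$. All other legs carry passive labels, with repetitions allowed. Let $M_{n,g}(W)$ be the $\Z$-module they generate modulo AS and IHX. The letter $Y$ will always denote a \emph{connected} diagram of this kind, of the size required by the formula in which it occurs.

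An \emph{operator} $G$ is a diagram whose legs are inputs, outputs or passive legs. To form $GY$, glue the outputs to the active legs of $Y$ with the same names. The inputs of $G$ then become active legs. There are four elementary operators:
\begin{itemize}
\item the \emph{chord} $t_{ab}$: two strands $a,b$, each running from an input to the output of the same name, joined by an edge;
\item the \emph{hair} $h_a$: a strand $a$ with a passive leg attached, whose label we omit from the notation;
\item the \emph{merge} $\mu_{ab}$: a vertex with inputs $a,b$ and one output;
\item the \emph{split} $s_a$: a vertex with input $a$ and two outputs.
\end{itemize}
A vertex on a strand has the cyclic order (input side, attached edge, output side). A \emph{word on} $N$ is a product, possibly empty, of chords and hairs with indices in $N$. Operators on disjoint sets of strands commute, and pushing gives
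\begin{gather}
[t_{ab},\,t_{ac}+t_{bc}]=0,\qquad [t_{ab},\,h_a+h_b]=0,\label{fourterm}\\
\mu_{ab}\,t_{cd}=(t_{ad}+t_{bd})\,\mu_{ab},\qquad \mu_{ab}\,h_c=(h_a+h_b)\,\mu_{ab}.\label{merge}
\end{gather}
In \eqref{merge}, $c$ is the output of $\mu_{ab}$. The hairs within one formula have the same label.

\begin{lemma}\label{peel}
A connected diagram with an active leg $a$ and at least one vertex is a combination of diagrams $s_aY$, $\mu_{ab}Y$ and $h_aY$. If the vertex next to $a$ lies on no cycle, the first type is not needed.
\end{lemma}

\begin{proof}
If that vertex lies on a cycle, the diagram has the form $s_aY$. Otherwise the leg $a$ is attached to a separating edge of a smaller connected diagram. Push it through the part on one side of this edge. In each resulting term it is attached next to another leg. This gives a merge if the other leg is active, and a hair if it is passive.
\end{proof}

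The next lemma is the usual combing of horizontal chord diagrams, compare \cite{Koh}.

\begin{lemma}\label{comb}
A word in which some letter involves the strand $o$ is a combination of words whose first letter involves $o$.
\end{lemma}

\begin{proof}
Move the first such letter to the left. Either it commutes with its left neighbour, or one of the following forms of \eqref{fourterm} applies:
\[
t_{ab}t_{ao}=t_{ao}(t_{ab}+t_{bo})-t_{bo}t_{ao},\qquad
h_at_{ao}=t_{ao}(h_a+h_o)-h_ot_{ao}.\qedhere
\]
\end{proof}

\subsection{Blocked states}

\begin{definition}
A \emph{state} with $g$ loops is a non-zero quotient $V$ of some $M_{n,g}(W)$ by a submodule that is invariant under the permutations of $W$. It is \emph{blocked} if all diagrams $t_{ab}Y$ and $h_aY$ vanish in $V$. An element of $V$ is \emph{antisymmetric} in $A\subset W$ if every transposition of two elements of $A$ changes its sign.
\end{definition}

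For the rest of this section, $V$ is a blocked state with $g>0$ loops.

\begin{lemma}\label{adjacent}
A diagram vanishes in $V$ if two of its active legs are attached to the same vertex or to adjacent vertices.
\end{lemma}

\begin{proof}
Call a combination of diagrams $t_{ab}Y$ and $h_aY$ \emph{reducible}. By \eqref{merge}, merges take reducible elements to reducible elements.

We show that $\mu_{ab}Y$ is reducible if $Y$ has a loop, by induction on the number of vertices. Apply lemma \ref{peel} to $Y$ at the leg $c$ to which $\mu_{ab}$ is glued. A term $\mu_{ab}s_cY'$ is reducible, because IHX turns $\mu_{ab}s_c$ into a difference of two chords. The terms $h_cY'$ and, by induction, $\mu_{cd}Y'$ are reducible already before $\mu_{ab}$ is applied.

Now suppose that the legs $a,b$ are attached to the two ends of an edge $e$. If $e$ is not separating, the diagram is $\pm t_{ab}Y$. If $e$ is separating, the vertex next to $a$ lies on no cycle. Lemma \ref{peel} then leaves only merges and hairs.
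\end{proof}

Suppose that a diagram is cut along some edges, and that one of the pieces is a tree. Choose one of the cut ends of this tree as its root. The tree is then a multilinear Lie monomial in its other ends. Replacing it by other monomials in the same letters defines a homomorphism from the multilinear part of the free Lie ring to $V$.

By lemma \ref{adjacent}, and since hairs vanish, we may compute in the quotient $\mathfrak L$ of the free Lie ring by the relations
$$[y,y']=0,\qquad [y,[y',x]]=0,\qquad [y,p]=0.$$
Here $y,y'$ are distinct active legs, $p$ is a passive leg, and $x$ is any element. All expressions below are multilinear. Write $\hat x$ for $\operatorname{ad}x$. Then
\begin{equation}\label{sandwich}
\hat y\,\hat y'=0,\qquad \hat y\,\hat x\,\hat y'=-\hat y'\,\hat x\,\hat y .
\end{equation}
The second identity follows by expanding $\operatorname{ad}[y,[y',x]]=0$. These are the linearized identities of Kostrikin's sandwich elements \cite{Kos}.

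\begin{lemma}\label{alternate}
Let $T$ be a multilinear Lie monomial in $r$ variables, let $y_1,\dots,y_r$ be active legs, and let $x_1,\dots,x_r\in\mathfrak L$. Then $T([y_1,x_1],\dots,[y_r,x_r])$ changes sign when two of the $y_i$ are exchanged.
\end{lemma}

\begin{proof}
Replace the $i$-th and $j$-th arguments by $x_i$ and $x_j$, apply $\hat y_i\hat y_j=0$, and use the Leibniz rule. A term vanishes if two active legs act on the same $x$. Two terms remain: the given element, and the one with $y_i,y_j$ exchanged.
\end{proof}

\subsection{Clusters}

\begin{definition}
A \emph{cluster} on a set $I$ of $r\ge1$ elements is an operator that is a tree with input set $I$, with $r+1$ outputs, and without passive legs. Its \emph{shape} is the tree spanned by the outputs, with bivalent vertices smoothed. For $\emptyset\ne I\subset W$, let $\Cl(I)\subset V$ be generated by the diagrams $KY$ with $K$ a cluster on $I$.
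\end{definition}

Root a cluster $K$ at any output. Let $x_1,\dots,x_r$ be the other outputs and $y_1,\dots,y_r$ the inputs. If two inputs meet at a vertex, then $K=0$ in $\mathfrak L$. Otherwise the Leibniz rule moves every $\hat y_i$ onto one of the letters $x_j$, and no letter can receive two of them. Lemma \ref{alternate} gives
\begin{equation}\label{standard}
K\in\Z\cdot T([y_1,x_1],\dots,[y_r,x_r]),
\end{equation}
where $T$ is the rooted shape of $K$. The same argument shows that a tree with $r+1$ inputs and $r+1\ge2$ outputs is zero in $\mathfrak L$.

\begin{lemma}\label{clusters}
Let $y_1,\dots,y_r$ be any ordering of $I$.
\begin{enumerate}
\item Every element of $\Cl(I)$ is antisymmetric in $I$.
\item $\Cl(I)$ is generated by the diagrams $KY$ with
$K=\big[[y_r,x_r],\big[\cdots\big[[y_2,x_2],[y_1,x_1]\big]\cdots\big]\big]$.
\item $\Cl(I)\subset\Cl(I')$ for $\emptyset\ne I'\subset I$.
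\end{enumerate}
\end{lemma}

\begin{proof}
The first statement follows from \eqref{standard} and lemma \ref{alternate}. For the second, write $T$ as a combination of right-normed brackets, put the $y_i$ in the required order, and rename the outputs. For the third, order $I$ so that $I'$ comes first. The sub-bracket containing the legs of $I'$ is a cluster on $I'$, and removing it from $KY$ leaves a connected diagram.
\end{proof}

\section{An algorithm that finds a narrow diagram}\label{sectalg}

Let $V_0$ be a state with one active leg and $g>0$ loops. We construct blocked states $V_1,V_2,\dots$, where the set $W_i$ of active legs of $V_i$ has $i$ elements.

To start, choose a longest word $w_0$ such that $w_0Y\ne0$ in $V_0$ for some $Y$. It consists of hairs. Let $V_1$ be the quotient by the kernel of the map $Y\mapsto w_0Y\in V_0$. This state is blocked and has $g$ loops.

Suppose that $V_i$ has been constructed and has a positive number of loops. \emph{Step $i$} is the following.
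\begin{enumerate}
\item Choose a largest set $I\subset W_i$ with $\Cl(I)\ne0$, and put $r_i=|I|$. Such sets exist, since $\Cl(\{a\})=V_i$ for every $a\in W_i$ by lemmas \ref{peel} and \ref{adjacent}.
\item Choose a cluster $K_i$ on $I$ with $K_iY\ne0$ for some $Y$. Let $N$ be its set of outputs, and put $O=W_i\setminus I$ and $W_{i+1}=N\sqcup O$.
\item Choose a longest word $w_i$ on $N$ with $K_iw_iY\ne0$ for some $Y$. Let $L_i$ be the number of chords in $w_i$, and put $G_i=K_iw_i$.
\item Let $V_{i+1}$ be the quotient of the module containing these $Y$ by the submodule
$$\{X: G_i\sigma X=0\text{ in }V_i\text{ for all permutations }\sigma\text{ of }W_{i+1}\}.$$
\end{enumerate}
Then $V_{i+1}$ is a state, and $G_i$ induces a map $V_{i+1}\to V_i$ that commutes with the permutations of $O$. If $X\ne0$ in $V_{i+1}$, then $G_i\sigma X\ne0$ for some $\sigma$.

\begin{proposition}\label{step}
$V_{i+1}$ is blocked. If it has no loops, then $I=W_i$.
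\end{proposition}

\begin{proof}
Let $o\in O$. For $b\in N$, the operator $K_it_{bo}$ is a cluster on $I\cup\{o\}$, so it acts as zero by the choice of $I$. So does $K_ih_o=h_oK_i$, because $V_i$ is blocked. By lemma \ref{comb},
\begin{equation}\label{touch}
K_iwY=0\quad\text{for every word $w$ on $N\cup\{o\}$ that involves $o$.}
\end{equation}

For the first claim it suffices to show that $G_ixY=0$ for every chord or hair $x$ on $W_{i+1}$, since permutations preserve the set of diagrams $xY$. If $x$ involves only $N$, this holds by the choice of $w_i$. If $x$ involves only $O$, it commutes with $G_i$, and $V_i$ is blocked. A chord between $N$ and $O$ is covered by \eqref{touch}.

Now suppose that $V_{i+1}$ has no loops and that there is an $o\in O$. By lemma \ref{peel}, every tree is a combination of diagrams $h_oY$ and $\mu_{ob}Y$. The operator $G_i$ kills $h_oY$. By lemma \ref{adjacent} it also kills $\mu_{ob}Y$ for $b\in O$. For $b\in N$, call the output of the merge $b$ again. By \eqref{merge}, $\mu_{ob}w_i=(w_i+w')\mu_{ob}$, where $w'$ is a sum of words involving $o$. Hence \eqref{touch} gives
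$$G_i\mu_{ob}Y=K_i\mu_{ob}w_iY.$$
This is zero, because $K_i\mu_{ob}$ is a tree with $r_i+1$ inputs and $r_i+1$ outputs. Thus $G_i=0$, contrary to its construction.
\end{proof}

Step $i$ lowers the number of loops by $r_i+L_i$. The algorithm therefore stops after some number $q\ge1$ of steps, at a state $V_{q+1}$ without loops, and
\begin{equation}\label{loops}
g=\sum_{i=1}^q(r_i+L_i),\qquad r_q=q.
\end{equation}

\begin{proposition}\label{output}
Some diagram of width at most $4q$ is non-zero in $V_0$.
\end{proposition}

\begin{proof}
Some comb $Y$ is non-zero in $V_{q+1}$. Hence there are permutations $\sigma_i$ such that
$$w_0\,K_1w_1\sigma_1\,K_2w_2\sigma_2\cdots K_qw_q\sigma_q\,Y\ne0\quad\text{in }V_0.$$
Order the vertices factor by factor, letter by letter within a word, and along the path within $Y$. A cut inside $K_i$ meets at most the $4r_i-1$ edges of $K_i$ and the $i-r_i$ other strands. Since $r_i\le i\le q$, these are fewer than $4q$ edges. Every other cut meets at most $q+2$ edges.
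\end{proof}

\section{Justification of the algorithm}\label{sectproof}

\begin{theorem}\label{thsteps}
The number of steps satisfies $q\le50\,g^{3/4}$.
\end{theorem}

This implies theorem \ref{thwidth}. Indeed, make one leg active and the others passive, and divide $M_{n,g}(\{1\})$ by the span of the diagrams of width at most $200\,g^{3/4}$. If the quotient were non-zero, it would be a state $V_0$ contradicting proposition \ref{output}. So these diagrams generate $M_{n,g}(\{1\})$. The relations preserve the multiset of passive labels, so the same is true for fixed diagrams.

By \eqref{loops}, the last cluster of the algorithm uses all active legs. To prove theorem \ref{thsteps}, we follow the resulting antisymmetry backwards through the steps, and show that little of it is lost in each one. This forces many earlier clusters to be large, unless the words $w_i$ contain many chords. Either way $g$ is large.

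\subsection{An identity in $\mathfrak L$}

Let $c_1,\dots,c_k,o_1,\dots,o_k$ be distinct active legs, and let $\tau_i$ exchange $c_i$ and $o_i$. Call an element of $\mathfrak L$, or an operator on $\mathfrak L$, \emph{negligible} if it is a sum of terms each of which, for some $i$, contains both $c_i$ and $o_i$ and changes sign under $\tau_i$. Brackets and products with further factors preserve this property. Negligible elements are killed by $\prod_{i=1}^k(1+\tau_i)$, since the $\tau_i$ commute. We write $\equiv$ for equality modulo negligible terms.

The symbol $J^e$ will stand for any product of $e$ operators $\eta_i=\operatorname{ad}[o_i,x_i']$, with distinct indices $i$ and arbitrary $x_i'\in\mathfrak L$.

\begin{lemma}\label{identity}
Let $\alpha=T([y_1,x_1],\dots,[y_r,x_r])$, where the active legs $y_1,\dots,y_r$ include $c_1,\dots,c_k$. Suppose that $T$ contains two disjoint sub-brackets, each consisting of two variables. Then, for $j\ge0$ and $z_1,\dots,z_j\in\mathfrak L$,
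$$J^e\,\hat z_1\cdots\hat z_j\,\hat\alpha\equiv0\qquad\text{if }e\ge5(j+1)^2.$$
\end{lemma}

\begin{proof}
(a) \emph{We have $\eta_i\hat\alpha\equiv\hat\alpha\eta_i$.} Indeed, $[[o_i,x_i'],\alpha]$ changes sign under $\tau_i$ by lemma \ref{alternate}.

\smallskip
(b) \emph{We have $J^4\hat\alpha\equiv0$.} By (a), and after renumbering, it suffices to treat $\eta_1\eta_2\,\hat\alpha\,\eta_3\eta_4$. By lemma \ref{alternate} we may assume that $c_1,c_3$ lie in one of the two given sub-brackets and $c_2,c_4$ in the other. Expand $\hat\alpha$ into products of the operators $\operatorname{ad}[y_i,x_i]$. In each product the factors containing $c_1$ and $c_3$ are neighbours, and so are those containing $c_2$ and $c_4$.

Every factor, including the four $\eta_i$, has the form $\hat y\hat x-\hat x\hat y$ with $y$ active. Multiply out. By \eqref{sandwich}, a term vanishes if a factor $\hat x\hat y$ is directly followed by a factor $\hat y'\hat x'$. So each remaining term consists of a left part made of factors $\hat y\hat x$ and a right part made of factors $\hat x\hat y$; either part may be empty. Again by \eqref{sandwich}, each part is antisymmetric in its letters $y$. The term is therefore negligible unless $c_i$ and $o_i$ lie in different parts for each $i\le4$.

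Now $o_1,o_2$ precede all the $c_i$, and $o_3,o_4$ follow them. So this would put $c_3,c_4$ in the left part and $c_1,c_2$ in the right part. The boundary between the parts would then lie between the neighbours $c_3,c_1$, and also between the neighbours $c_4,c_2$. This is impossible.

\smallskip
(c) \emph{We have $\operatorname{ad}(J^{11}z)\,\hat\alpha\equiv0$.} Write $J^{11}z=J^7z'$ with $z'=J^4z$. By (a) and (b), $[\alpha,z']\equiv0$. The operator in question is a sum of terms $\pm J^f\hat z'J^{7-f}\hat\alpha$. If $f\le3$, use (b). If $f\ge4$, move $\hat\alpha$ to the left past $J^{7-f}$ and $\hat z'$, and then use (b).

\smallskip
(d) We prove the lemma by induction on $j$. The case $j=0$ follows from (b). For $j>0$ it suffices to treat
$$J^{5j^2}\,J^{10j+4}\,\hat z_1\cdots\hat z_j\,\hat\alpha .$$
Move the factors of $J^{10j+4}$ to the right, using $\eta\hat z=\operatorname{ad}(\eta z)+\hat z\eta$. Terms in which four or more of them reach $\hat\alpha$ are negligible by (b). In any other term, some $z_i$ has absorbed at least eleven of them. By (a), the factors that did reach $\hat\alpha$ can be moved to its right.

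By the induction hypothesis, the factor $J^{5j^2}$ on the left allows us to permute the $j$ operators in the middle, since a commutator lowers their number by one. So we can put the one of the form $\operatorname{ad}(J^{11}z)$ next to $\hat\alpha$ and apply (c).
\end{proof}

\subsection{Going back one step}

A \emph{cherry} of a tree is a pair of legs attached to the same vertex. Call an output of a cluster \emph{good} if the shape has two disjoint cherries that do not contain it. Every tree with at least four legs has two disjoint cherries. Hence all but at most four outputs of any cluster are good.

Consider step $i<q$, with the notation $I,N,O$ of section \ref{sectalg}.

\begin{lemma}\label{link}
Let $\lambda\ge1$ be an integer and $k=5\lambda^2$. Let $a\in N$ be a good output of $K_i$ that is involved in fewer than $\lambda$ chords of $w_i$. Let $c_1,\dots,c_k\in I$ and $o_1,\dots,o_k\in O$ be distinct. Then every $X\in\Cl(\{o_1,\dots,o_k,a\})\subset V_{i+1}$ satisfies
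$$(1+\tau_1)\cdots(1+\tau_k)\,G_iX=0\quad\text{in }V_i.$$
\end{lemma}

\begin{proof}
By lemma \ref{clusters}, applied in $V_{i+1}$, we may assume that $X=K'Y$ with $K'=[[a,x_0'],\beta]$. Here $\beta$ is a Lie monomial in $[o_1,x_1'],\dots,[o_k,x_k']$.

In the diagram $K_iw_iK'Y$, cut the outputs of $K'$, the outputs of $K_i$ other than $a$, and the chords of $w_i$ that end on the strand $a$. The piece containing $K_i$, the strand $a$ and $K'$ is a tree. Give it the root of $K'$. Apply \eqref{standard} to $K_i$ rooted at $a$. The tree becomes an integer multiple of
$$\hat\beta\,\hat x_0'\,\hat v_1\cdots\hat v_b\,\alpha .$$
Since $a$ is good, $\alpha$ has the form required in lemma \ref{identity}. The letters $v_1,\dots,v_b$ are the edges attached to the strand $a$. Fewer than $\lambda$ of them are ends of chords, and the others are passive legs.

For a passive leg $p$, the derivation $\hat p$ commutes with every $\hat y$. The Leibniz rule thus absorbs it into the letters to its right, including the arguments $x$ of $\alpha$, without changing the form of the expression. Moreover, $\hat\beta$ is a combination of products $J^k$. We arrive at a combination of elements
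$$J^k\,\hat z_1\cdots\hat z_j\,\hat z_{j+1}\,\alpha=-J^k\,\hat z_1\cdots\hat z_j\,\hat\alpha\,z_{j+1},\qquad 1\le j+1\le\lambda.$$
They are negligible by lemma \ref{identity}.
\end{proof}

Theorem \ref{thsteps} is trivial for $q\le3$. From now on assume $q\ge4$, and put
$$\nu=\lceil q/4\rceil,\qquad \lambda_i=\big\lceil (L_i+1)^{1/3}\big\rceil,\qquad d_i=12\lambda_i^2 .$$

\begin{definition}
For $1\le i\le q$, a \emph{witness} in $V_i$ consists of a non-zero element $X\in V_i$ and a set $A\subset W_i$ with $|A|\ge q/2$, such that $X$ is antisymmetric in $A$ and lies in $\Cl(S)$ for some $S\subset A$ with $|S|=\nu$.
\end{definition}

By antisymmetry and lemma \ref{clusters}, $X$ then lies in $\Cl(S)$ for \emph{every} non-empty $S\subset A$ with $|S|\le\nu$. If $V_i$ has a witness, then $r_i\ge q/4$, because $I$ was chosen as large as possible.

\begin{proposition}\label{back}
Let $1\le i<q$, and let $(X',A')$ be a witness in $V_{i+1}$ with $|A'|\ge q/2+d_i$. Then $V_i$ has a witness whose set has at least $|A'|-d_i$ elements.
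\end{proposition}

\begin{proof}
After applying a permutation to $(X',A')$, we may assume that $X=G_iX'$ is non-zero. Put $A_N=A'\cap N$, $A_O=A'\cap O$ and $\lambda=\lambda_i$.

The element $X$ lies in $\Cl(I)$, so it is antisymmetric in $I$. It is also antisymmetric in $A_O$. Clusters on subsets of $O$ commute with $G_i$. Together with lemma \ref{clusters} this gives
\begin{equation}\label{inherit}
X\in\Cl(S)\quad\text{if $|S|=\nu$, and $S\subset I$ or $S\subset A_O$.}
\end{equation}
If $|A_N|\le2\lambda^2+3$, then $|A_O|\ge|A'|-d_i$, and $(X,A_O)$ is the required witness.

Suppose that $|A_N|\ge2\lambda^2+4$. At most $2L_i/\lambda<2\lambda^2$ strands are involved in $\lambda$ or more chords of $w_i$. Hence $A_N$ contains a good output $a$ involved in fewer than $\lambda$ chords. Put $k=5\lambda^2$. From $|A'|\le q$ we get $d_i\le q/2$, so $k+1\le6\lambda^2\le\nu$. Thus $X'\in\Cl(\{o_1,\dots,o_k,a\})$ for all distinct $o_1,\dots,o_k\in A_O$, and lemma \ref{link} applies to them.

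Choose a maximal family of disjoint transpositions $\tau_1,\dots,\tau_l$, possibly empty, each exchanging an element of $I$ with an element of $A_O$, such that
$$X_1=(1+\tau_1)\cdots(1+\tau_l)\,X\ne0 .$$
Lemma \ref{link} shows that $l<k$. Let $E$ be the set of the $2l$ legs that are moved, and put $A=(I\cup A_O)\setminus E$. The element $X_1$ is antisymmetric in $I\setminus E$ and in $A_O\setminus E$. By maximality, it also changes sign under every transposition between these two sets. So it is antisymmetric in $A$. Since $|I|=|N|-1$,
$$|A|\;\ge\;|A'|-1-2l\;\ge\;|A'|-d_i\;\ge\; q/2 .$$
Hence one of $I\setminus E$ and $A_O\setminus E$ contains a set $S$ with $\nu$ elements. The transpositions $\tau_1,\dots,\tau_l$ fix $S$, so they preserve $\Cl(S)$. By \eqref{inherit}, $X_1\in\Cl(S)$, and $(X_1,A)$ is a witness.
\end{proof}

\subsection{Verification of the bound on the number of steps}

\begin{proof}[Proof of theorem \ref{thsteps}]
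Since $r_q=q$, there is a non-zero $X\in\Cl(W_q)$. By lemma \ref{clusters}, $(X,W_q)$ is a witness in $V_q$.

Let $j$ be the largest index with $d_j+\dots+d_{q-1}>q/2$. It exists because every $d_i$ is at least $12$. By proposition \ref{back} and downward induction, each $V_i$ with $j<i\le q$ has a witness whose set has at least $q-(d_i+\dots+d_{q-1})$ elements. Therefore $r_i\ge q/4$ for these $i$, and \eqref{loops} gives
$$g\;\ge\;\sum_{i=j}^{q-1}(r_{i+1}+L_i)\;\ge\;\sum_{i=j}^{q-1}(q/4+L_i).$$
On the other hand, since $q\ge4$,
$$d_i\;\le\;48\,(L_i+1)^{2/3}\;\le\;48\,(q/4+L_i)^{2/3}\;\le\;48\,(q/4)^{-1/3}(q/4+L_i).$$
Summing over $j\le i<q$ yields $q/2<48\,(q/4)^{-1/3}g$. Hence $q<4\,(24g)^{3/4}<50\,g^{3/4}$.
\end{proof}

\section{Counting the generators}\label{sectcount}

\subsection{Skeleta}

We apply theorem \ref{thwidth} recursively. The count that follows is an instance of the known principle that graph classes with small separators are small, compare \cite{DN}.

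Consider graphs of valence at most three on the vertices $1,\dots,n$, with multiple edges and self-loops allowed. For $n=1$, call every such graph \emph{separated}. For $n\ge2$, call it separated if at most $200\,n^{3/4}$ edges join the first $\lceil n/2\rceil$ vertices to the others, and the graphs induced on both halves are separated.

\begin{lemma}\label{count}
There are $e^{O(n)}$ separated graphs on $n$ vertices.
\end{lemma}

\begin{proof}
Repeated halving produces a family of intervals. For an interval of length $b\ge2$, there are at most $(b^2)^{200b^{3/4}}$ choices for the edges between its halves. The intervals with length in $(2^{j-1},2^j]$ are pairwise disjoint, so there are at most $n2^{1-j}$ of them. The self-loops can be chosen in $2^n$ ways. The logarithm of the number of graphs is thus at most
\[
n\log2+\sum_{j\ge1}n2^{1-j}\cdot400\cdot2^{3j/4}\,j\log2=O(n).\qedhere
\]
\end{proof}

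\begin{proof}[Proof of theorem \ref{thskel}]
Let $D$ be a connected fixed diagram with $g\ge2$ loops, and let $U$ be a set of $n$ vertices of its skeleton. Cut $D$ once on every edge of the skeleton that leaves $U$. Let $D_U$ be the part containing $U$, with the cut ends as anchors. We claim that, by relations inside $D_U$, we can write $D$ as a combination of diagrams in which this part has $n$ skeleton vertices, and these induce a separated graph for a suitable numbering.

This is trivial for $n=1$. Let $n\ge2$. Each component of $D_U$ has at least one leg, counting anchors, and at most $n/2+1\le n$ loops. Rewrite it by theorem \ref{thwidth}, or in terms of combs if it is a tree. Its numbers of loops and anchors do not change, so neither does the number of its skeleton vertices.

In each resulting term, order these vertices component by component, with width at most $200\,n^{3/4}$, and divide them into two halves. Apply the claim inductively to the first half and then to the second. Rewriting one half changes neither the graph induced on the other half nor the number of edges between the halves. This proves the claim.

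Now take for $U$ all $2g-2$ vertices. By lemma \ref{count}, at most $C^g$ skeleta are needed, for a suitable absolute constant $C$.

Fix a spanning tree and a base vertex in each of these skeleta. A diagram with this skeleton is obtained by attaching trees to the edges. As usual (compare \cite{Ku}), push the attached trees off the spanning tree, away from the base vertex and beginning with the outermost ones. Then expand them by IHX into single legs. All $u$ legs now lie on the $g$ edges outside the spanning tree. Up to sign and the numbering of the legs, there are $\binom{u+g-1}{u}=\binom mu$ such diagrams. For $g=1$ the same expansion leaves only the wheel with $u=m$ legs. This proves the bound for $\B_{m,u}$.
\end{proof}

\subsection{Diagrams on lines}

\begin{proof}[Proof of theorem \ref{main}]
The preceding proof gives a set $\Omega_m$ of connected free diagrams of degree $m$, such that every connected fixed diagram of degree $m$ is a combination of members of $\Omega_m$ with numbered legs. It has at most $C^{m-u+1}\binom mu$ members with $u\le m$ legs, and one comb with $m+1$ legs.

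For each member, and each assignment of its legs to the $\ell$ lines, choose one order of the legs on every line. By STU, exchanging two neighbouring legs changes a connected diagram by a connected diagram with fewer legs. By induction on the number of legs, the chosen diagrams therefore generate $\P_m(\ell)$. Their number is at most
$$\ell^{m+1}+\sum_{u=1}^m C^{m-u+1}\binom mu\ell^u\;\le\;\ell^{m+1}+C(C+\ell)^m\;\le\;(C+\ell)^{m+1}.$$
The statement on invariants follows from theorem \ref{classical}.
\end{proof}

\begin{proof}[Proof of corollary \ref{corall}]
Apply the same argument to each component of a diagram. It shows that $\A_m(\ell)$ has a generating set indexed by the multisets of the connected generators above, of total degree $m$. Their number is at most the coefficient of $x^m$ in
$$\prod_{j\ge1}(1-x^j)^{-(C+\ell)^{j+1}}.$$
This product converges for $|x|<1/(C+\ell)$, which gives the first statement. The second follows from theorem \ref{classical} by summing over the degrees up to $m$.
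\end{proof}

\begin{proof}[Proof of corollary \ref{corlinks}]
As for knots, the rational invariants of degree $\le m$, modulo those of lower degree, embed in $\operatorname{Hom}(\A_m(\ell),\Q)$, see \cite{BN2}. So corollary \ref{corall} gives the upper bound.

The lower bound is known. Let $N_m$ be the dimension of the degree $m$ part of the free Lie algebra on $\ell$ generators. Milnor's invariants of length $m+1$ are Vassiliev invariants of degree $\le m$ of string links, and $\ell N_m-N_{m+1}$ of them are linearly independent, see \cite{BN2,HM}. By Witt's formula this number is asymptotic to $\ell^{m+1}/(m(m+1))$.
\end{proof}

\section{Remarks on the bound}

The constant $C$ is effective but enormous, and we have not tried to optimize it. In particular, our bound gives no new exact value beyond the table in \cite{Kn}.

For knots we have not determined the true order of growth. Theorem \ref{main} and Dasbach's bound place $\log\rk\P_m$ between constant multiples of $\sqrt m$ and of $m$. We have not been able to decide whether the growth is subexponential. By theorem \ref{thskel}, diagrams with $o(m)$ loops contribute only $e^{o(m)}$ to the rank. Exponential growth could therefore come only from diagrams whose number of loops is proportional to the degree.

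\end{document}
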